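\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\A{{\mathcal A}}
\newcommand\E{{\mathcal E}}
\newcommand\J{{\mathcal J}}
\newcommand\K{{\mathcal K}}
\newcommand\N{{\mathcal N}}
\newcommand\one{\mathbf 1}
\newcommand\dis{\operatorname{dis}}

\title[]{Determining the dimensions in which Rosser's sieve is optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rosser's sieve is known to be best possible in dimensions $1/2$ and $1$. We decide whether it is best possible in each dimension $0<\kappa<1$. If $\beta(\kappa)$ denotes its sifting limit, the equation $\kappa\beta(\kappa)=4\kappa-2$ has exactly one root $\kappa_0$ in $(1/2,1)$, close to $0.81$. For $\kappa\le\kappa_0$ we construct sequences which attain both bounds of the sieve. For $\kappa_0<\kappa<1$ we prove that both bounds can be improved, and that the true sifting limit is smaller than $\beta(\kappa)$.
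\end{abstract}

\maketitle

\section{Introduction}

A sieve estimates how much of a sequence is free of small prime factors, knowing only how much of it lies in the multiples of each $d$ up to some level. Let $\A=(a_n)$ be a finitely supported sequence of nonnegative numbers, and let $\A_d$ be its restriction to the multiples of $d$. Given $X>0$ and a multiplicative function $g$ with $0\le g(p)<1$, put
$$
P(z)=\prod_{p<z}p,\qquad V(z)=\prod_{p<z}(1-g(p)),\qquad S(\A,z)=\sum_{(n,P(z))=1}a_n,
$$
$$
r_d=\sum_{d\mid n}a_n-g(d)X,\qquad R(D,z)=\sum_{d<D,\ d\mid P(z)}|r_d|.
$$
Throughout, $g$ is fixed and has dimension $\kappa$, in the sense that
\begin{equation}\label{dim}
g(p)=O(1/p),\qquad \sum_{p<z}g(p)\log p=\kappa\log z+O(1).
\end{equation}
For $s>0$, consider all families of sequences with $D\to\infty$, $z=D^{1/s}$ and $R(D,z)=o(XV(z))$. Let $F^*(s)$ and $f^*(s)$ be the supremum and the infimum of the limit points of $S(\A,z)/XV(z)$ over these families. They are the best bounds that a sieve of dimension $\kappa$ can give. The number $\beta^*=\inf\{s:f^*(s)>0\}$ is the sifting limit.

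Rosser's sieve, also called the $\beta$-sieve, was analysed in every dimension by Iwaniec (\cite{I}; see also \cite{ILR} and \cite[Ch.~11]{FI}). It gives explicit functions $F$ and $f$ with $f\le f^*\le F^*\le F$, and an explicit number $\beta=\beta(\kappa)\ge\beta^*$. These bounds are attained for $\kappa=1$, by Selberg's parity examples, and for $\kappa=1/2$ (\cite{S}, \cite{I2}). For $\kappa>1$ there are better sieves (\cite{DH}, \cite{B}). For the remaining dimensions the following question has been open (see, for instance, \cite{HB}).

\bigskip
\noindent\textbf{Problem.}
For which $\kappa\in(0,1)$ do we have $F^*=F$ and $f^*=f$? Is $\beta^*=\beta$ when $1/2<\kappa<1$?

\bigskip
We solve this problem. As in \cite{S} and \cite{HB}, we regard it as a linear program, so that a sequence is extremal when the terms which the sieve discards are negligible for it. The solution has three ingredients.

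\medskip
\noindent\textbf{The first ingredient: a candidate measure.} We replace an integer by the set of the logarithms of its prime factors. (Sequences are also built from such data in \cite{FM}, for a different problem.) We prescribe the mass of the sets which contain a given set and have the same least element. Inclusion--exclusion then produces a signed measure with the correct level of distribution, which attains Rosser's bound.

\medskip
\noindent\textbf{The second ingredient: one free constant.} Suppose $\kappa>1/2$. For integers with many prime factors of every size, extremality determines the measure except for the mass $C$ of one thin layer beyond the level. Positivity imposes two conditions on $C$, from opposite ends of the range.

\bigskip
\begin{center}
\begin{tabular}{||l|c||}
\hline
Unused part of the level & Condition on $C$\\
\hline
just above Rosser's cutoff & $C\ge 2/(\kappa\beta)$\\
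\hline
large & $C=1/(2\kappa-1)$\\
\hline
\end{tabular}
\end{center}
\bigskip

\noindent
They are compatible exactly when $\kappa\beta\ge4\kappa-2$. In that case we place the layer by means of the two least prime factors, and prove that the whole measure is positive.

\medskip
\noindent\textbf{The third ingredient: a Poisson average.} When the two conditions conflict, we combine them into sieve weights on integers whose prime factors imitate a Poisson process of high intensity. These weights show that the discarded terms always have positive total mass.

\medskip
Section \ref{pre} recalls Rosser's sieve and states three analytic lemmas, whose proofs are postponed to Section \ref{proofs}. The measure is defined in Section \ref{meas}, and its positivity is proved in Section \ref{pos}. Sections \ref{low} and \ref{high} prove the two parts of our main result.

\begin{theorem}\label{main}
The equation $\kappa\beta(\kappa)=4\kappa-2$ has exactly one root $\kappa_0$ in $(1/2,1)$, and $2/3<\kappa_0<6/7$. Let $g$ satisfy \eqref{dim}.

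\noindent
(1) If $0<\kappa\le\kappa_0$, then $F^*(s)=F(s)$ and $f^*(s)=f(s)$ for all $s>0$. In particular $\beta^*=\beta$.

\noindent
(2) If $\kappa_0<\kappa<1$, then $F^*(s)<F(s)$ and $f^*(s)>f(s)$ for all $s\ge\beta$. Moreover $\beta^*<\beta$.
\end{theorem}

The tabulated values $\beta(0.8)\approx1.51$ and $\beta(0.85)\approx1.63$ (\cite[Ch.~11]{FI}) place $\kappa_0$ near $0.81$. The proofs do not use these values. Part (2) is qualitative: we do not determine $F^*$, $f^*$ or $\beta^*$ in that range.

\section{Preliminaries}\label{pre}

Let $0<\kappa<1$. We use the following form of Iwaniec's theorem (\cite[Th.~1]{I}, \cite[Ch.~11]{FI}). There are constants $\beta$, $A>0$ and $B\ge0$, and functions $F$ and $f$, continuous on $(0,\infty)$ and $[\beta,\infty)$ respectively, such that
\begin{equation}\label{dde}
\begin{aligned}
s^\kappa F(s)&=A\quad(s\le\beta+1),& (s^\kappa F(s))'&=\kappa s^{\kappa-1}f(s-1)\quad(s>\beta+1),\\
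\beta^\kappa f(\beta)&=B,& (s^\kappa f(s))'&=\kappa s^{\kappa-1}F(s-1)\quad(s>\beta).
\end{aligned}
\end{equation}
We have $\beta=1$ for $\kappa\le1/2$ and $\beta>1$ for $\kappa>1/2$, while $B=0$ for $\kappa\ge1/2$. Also $f\le F$, and both functions are $1+O(e^{-s})$ as $s\to\infty$. Set $f(s)=0$ for $s<\beta$. Then, uniformly for $s=\log D/\log z$ in compact subsets of $(0,\infty)$,
\begin{equation}\label{ri}
XV(z)(f(s)-o(1))-R(D,z)\le S(\A,z)\le XV(z)(F(s)+o(1))+R(D,z).
\end{equation}
The upper bound for $s<\beta+1$ follows from the case $s=\beta+1$, because $S(\A,z)$ decreases with $z$ and \eqref{dim} gives
\begin{equation}\label{mert}
\sum_{z_0\le p<z}g(p)=\kappa\log\frac{\log z}{\log z_0}+O\Big(\frac1{\log z_0}\Big),\qquad
\frac{V(z_0)}{V(z)}\sim\Big(\frac{\log z}{\log z_0}\Big)^\kappa\quad(z_0\to\infty).
\end{equation}

We write
$$
b=\beta-1,\qquad F^+=F,\qquad F^-=f,\qquad F_b=F\one_{(b,\infty)},\qquad d\nu(t)=\kappa\,dt/t.
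$$
Put $\phi^\pm(\ell,y)=y^{-\kappa}F^\pm(\ell/y)$ and $\phi_b(\ell,y)=y^{-\kappa}F_b(\ell/y)$. For $\ell>0$ and $0<y_0<y$, equations \eqref{dde} become
\begin{equation}\label{buch}
\begin{aligned}
\phi^+(\ell,y_0)&=\phi^+(\ell,y)+\int_{y_0}^y\phi^-(\ell-t,t)\,d\nu(t),\\
\phi^-(\ell,y_0)&=\phi^-(\ell,y)+\int_{y_0}^y\phi_b(\ell-t,t)\,d\nu(t)+B\ell^{-\kappa}\one_{y_0\le\ell<y}.
\end{aligned}
\end{equation}

For a finite set $e$ of positive numbers, $u(e)$ is the sum of its elements. We integrate over finite sets by the rule
$$
\int_{e\subset I}\varphi(e)=\sum_{k\ge0}\frac1{k!}\int_{I^k}\varphi(\{t_1,\dots,t_k\})\,d\nu(t_1)\cdots d\nu(t_k).
$$
For $j=0,1$, let $\Omega_j(v)$ be the measure of the sets $e\subset(1,\infty)$ with $|e|\equiv j\pmod 2$ and $u(e)\le v$. Let $\omega_j=\Omega_j'$ on $(0,\infty)$, $\Omega=\Omega_0+\Omega_1$ and $\omega=\omega_0+\omega_1$. The empty set gives $d\Omega_0$ a unit mass at $0$. Writing $u(e)$ as the sum of the elements of $e$ and integrating over one of them, we get
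\begin{equation}\label{om}
v\omega_0(v)=\kappa\Omega_1(v-1),\qquad v\omega_1(v)=\kappa\Omega_0(v-1).
\end{equation}
In particular $\Omega(v)/v$ is decreasing. Since $\nu$ is invariant under dilations, the corresponding densities for subsets of $(\eta,\infty)$ are $\eta^{-1}\omega_j(v/\eta)$.

\begin{lemma}\label{lom}
We have $\Omega_0(v)\sim cv^\kappa$ as $v\to\infty$, for some $c>0$. If $\kappa\le6/7$, then $\Omega_1(v)/(v+1)^\kappa$ is nondecreasing.
\end{lemma}

Set $A_0=bF(b)=Ab^{1-\kappa}$ if $\kappa>1/2$, and $A_0=1$ otherwise. Define
$$
A_0Y^+=F_b*d\Omega_0-f*d\Omega_1,\qquad A_0Y^-=f*d\Omega_0-F_b*d\Omega_1.
$$
When $x$ is the argument of $Y^\pm$, we always write $w=x-b$ and $W=w+1$.

\begin{lemma}\label{lY}
For $\kappa>1/2$,
$$
x^\kappa Y^+(x)=\int_{[0,w]}(v+b)^{\kappa-1}d\Omega_0(v),\qquad
x^\kappa Y^-(x)=-\int_{[0,w]}(v+b)^{\kappa-1}d\Omega_1(v).
$$
For $\kappa\le1/2$,
$$
x^\kappa Y^-(x)=B\int_{[0,x-1]}(v+1)^{\kappa-1}d\Omega_0(v).
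$$
\end{lemma}

For $1/2<\kappa<1$ we need the constants
$$
C=\frac1{2\kappa-1},\qquad \rho=(1-\kappa)C=\kappa C-1,\qquad a=b\rho.
$$

\begin{lemma}\label{lb}
Let $1/2<\kappa<1$.

\noindent
(1) $b<\kappa$, $\ a\le\frac23(1-b)$ and $\kappa a\le\min\{\frac14,1-\kappa\}$.

\noindent
(2) $\kappa Cb^{1-\kappa}x^\kappa\le x+1-b-a$ for all $x>0$.

\noindent
(3) For $w>0$,
$$
x\big(Y^+(x)-Y^-(x)\big)\ge\kappa C\,\Omega(w)\Big(1-\frac{\kappa-b}{2\kappa w}\Big).
$$

\noindent
(4) There is $\kappa_0\in(2/3,6/7)$ such that $\kappa\beta-(4\kappa-2)$ is positive for $\kappa<\kappa_0$, zero for $\kappa=\kappa_0$, and negative for $\kappa>\kappa_0$.
\end{lemma}

\section{A measure on finite sets}\label{meas}

For $\kappa>1/2$ and $\eta\ge1$, put
$$
\Delta(\eta)=b-b\,(1+\rho-\rho\eta^{1-\kappa})_+^{1/(1-\kappa)}.
$$
With $\zeta=\eta^{1-\kappa}$ we have $\eta\Delta'(\eta)=a\zeta(1+\rho-\rho\zeta)_+^{\kappa/(1-\kappa)}$. Where this is positive, its logarithmic derivative in $\zeta$ is $1/\zeta-(1+\rho)/(1+\rho-\rho\zeta)<0$. Hence $\eta\Delta'(\eta)$ decreases from the value $a<1$. Since $\Delta(1)=0$, it follows that
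\begin{equation}\label{del}
0\le\Delta'\le a/\eta,\qquad 0\le\Delta\le a\log\eta,\qquad \eta\Delta'-\Delta\le a(1-\log\eta)_+.
\end{equation}

Fix a sign $\epsilon$. Let $m$ be a nonempty finite set of positive numbers. Write $y$ for its least element, $y'$ for the next one ($y'=\infty$ if there is none), and $\ell=1-u(m)$. The \emph{type} of $m$ is the sign $\epsilon(m)=\epsilon(-1)^{|m|}$. We describe measures on finite sets by their densities for the integration rule of Section \ref{pre}, allowing Dirac factors $\delta$. Define
\begin{equation}\label{defK}
\K(m)=\begin{cases}
\phi_b(\ell,y)+\kappa^{-1}By^{1-\kappa}\,\delta(\ell),&\epsilon(m)=+,\\
\phi^-(\ell,y)+A_0Cy^{1-\kappa}\,\delta\big(\ell+y-\sigma(y,y')\big),&\epsilon(m)=-,
\end{cases}
\end{equation}
where
$$
\sigma(y,y')=y\big(b-\Delta(y'/y)\big)=b\big(\kappa Cy^{1-\kappa}-\rho y'^{\,1-\kappa}\big)_+^{1/(1-\kappa)}.
$$
The second Dirac term is included only if $\kappa>1/2$ and $|m|\ge2$. By \eqref{del}, its argument is strictly decreasing in each element other than $y$, so it defines a measure.

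The candidate measure is
\begin{equation}\label{defJ}
\J(m)=\int_{e\subset(y,\infty)}(-1)^{|e|}\K(m\cup e),
\end{equation}
with mass $A$ at the empty set if $\epsilon=+$, and no mass there if $\epsilon=-$. Both $\K$ and $\J$ are carried by sets with $u(m)\le2$. Thus the sums over $|e|$ are finite, and $\J$ is a finite signed measure on the subsets of $[y_0,\infty)$ for each $y_0>0$.

\begin{theorem}\label{tcor}
The $\J$-mass of the subsets of $[y_0,\infty)$ is $\phi^\epsilon(1,y_0)$. On the nonempty sets $m\subset[y_0,\infty)$ with $\ell>y_0$ we have
\begin{equation}\label{cor}
\int_{e\subset[y_0,\infty)}\J(m\cup e)=\phi^{\epsilon(m)}(\ell,y_0).
\end{equation}
\end{theorem}

\begin{proof}
Inverting \eqref{defJ} gives $\int_{e\subset(y,\infty)}\J(m\cup e)=\K(m)$. Hence the mass in the first assertion is $\J(\emptyset)+\int_{y_0}^\infty\K(\{t\})\,d\nu(t)$. This is $\phi^\epsilon(1,y_0)$, by \eqref{buch} with $y\to\infty$.

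Sorting the sets $m\cup e$ by their least element, we see that the left side of \eqref{cor} is
$$
\K(m)+\int_{y_0}^y\K(m\cup\{t\})\,d\nu(t).
$$
The Dirac terms of $\K(m)$ vanish for $\ell>0$. If $m$ has type $-$, the result is the second line of \eqref{buch}. If $m$ has type $+$ and $\kappa\le1/2$, it is the first line.

Finally, let $m$ have type $+$ and let $\kappa>1/2$. The function $\sigma(t,y)$ increases with $t$ up to $\sigma(y,y)=by$. Where it is positive, it satisfies $\sigma^{-\kappa}\partial_t\sigma=\kappa Cb^{1-\kappa}t^{-\kappa}$. Also $\sigma(y_0,y)\le by_0<\ell$. So the Dirac term of $\K(m\cup\{t\})$ contributes
$$
A_0\kappa C\int_{y_0}^yt^{-\kappa}\delta(\ell-\sigma(t,y))\,dt=A\ell^{-\kappa}\one_{\ell<by}=\phi^+(\ell,y)-\phi_b(\ell,y).
$$
The first line of \eqref{buch} completes the proof.
\end{proof}

\section{When is the measure positive?}\label{pos}

\begin{theorem}\label{tpos}
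If $0<\kappa\le\kappa_0$, then $\J\ge0$ for both choices of $\epsilon$.
\end{theorem}

\begin{proof}
Let $m$ be nonempty, put $x=\ell/y$, and divide the elements of $e$ in \eqref{defJ} by $y$.

Suppose first that $\kappa\le1/2$. For type $+$ we get
$$
y^\kappa\J(m)=Y^+(x)+\kappa^{-1}B\big(\delta(x)+\omega_0(x)\big).
$$
Lemma \ref{lY} gives $Y^-\ge0$, so $Y^+\ge Y^+-Y^-=(F_b-f)*d\Omega\ge0$. For type $-$, Lemma \ref{lY} and \eqref{om} give
$$
y^\kappa\J(m)=Y^-(x)-\kappa^{-1}B\omega_1(x)=B\int_{[0,x-1]}\big(x^{-\kappa}(v+1)^{\kappa-1}-x^{-1}\big)\,d\Omega_0(v)\ge0.
$$

Now let $1/2<\kappa\le\kappa_0$. By Lemma \ref{lb}(4), we have $\kappa C\beta\ge2$ and $\kappa<6/7$. Put $\eta_0=y'/y$. For nonempty $e\subset(1,\infty)$, define
$$
\tilde u(e)=u(e)-\min e+\psi(\min e),\qquad\text{where}\quad \psi(t)=t-\Delta(\min\{t,\eta_0\}).
$$
The function $\psi$ is increasing and $\psi(1)=1$, so $\tilde u(e)\ge|e|$. Let $\Phi_j(W)$ be the density of $\tilde u$ at $W$ over the nonempty sets with $|e|\equiv j\pmod2$.

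The Dirac term of $\K(m\cup e)$ is located at $\tilde u(e)=W$. Therefore, apart from the nonnegative Dirac term with $e=\emptyset$, the quantity $y^\kappa\J(m)/A_0$ equals
$$
J^-=Y^-(x)+C\Phi_0(W)\qquad\text{or}\qquad J^+=Y^+(x)-C\Phi_1(W),
$$
according to the type of $m$. Both vanish for $w<0$. We prove in three steps that both are nonnegative.

\medskip
\noindent\textbf{First step.} \textit{$J^-\ge0$.}

For $w\le1$ both terms of $J^-$ vanish, so let $w>1$. For a test function $\varphi$,
$$
\varphi(\tilde u(e))=\varphi(u(e))-\int_1^{\eta_0}\one_{\min e>\eta}\,\Delta'(\eta)\,\varphi'(u(e)-\Delta(\eta))\,d\eta.
$$
We integrate over the nonempty even sets $e$, and then by parts. As $\omega_0$ is locally Lipschitz, this gives
$$
\Phi_0(W)=\omega_0(W)+\int_1^{\eta_0}\Delta'(\eta)\,\eta^{-2}\,\omega_0'\Big(\frac{W+\Delta(\eta)}\eta\Big)\,d\eta.
$$
By \eqref{om} and Lemma \ref{lom}, $v^{1-\kappa}\omega_0(v)$ is nondecreasing. Hence, with $t=W+\Delta(\eta)$,
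$$
\eta^{-2}\omega_0'(t/\eta)\ge-(1-\kappa)\frac{\kappa\Omega_1(t/\eta-1)}{t^2}\ge-(1-\kappa)\frac{\omega_0(W)}W,
$$
where we used $t/\eta\le W\le t$.

The integrand vanishes for $\eta>\eta_1$, where $2\eta_1-\Delta(\eta_1)=W$. By \eqref{del},
$$
W/2\ge1+(1-a/2)(\eta_1-1)\ge\eta_1^{1-a/2}.
$$
So Lemma \ref{lb}(1) gives
$$
\Delta(\eta_1)\le a\log\eta_1\le\tfrac32a\log(W/2)\le(1-b)\log(W/2).
$$
We conclude that
\begin{equation}\label{f1}
C\Phi_0(W)\ge\frac{\kappa C\,\Omega_1(w)}W\Big(1-\frac{(1-\kappa)(1-b)\log(W/2)}W\Big).
\end{equation}

Next, integrate by parts in Lemma \ref{lY} and use $\Omega_1(v)\le\Omega_1(w)(v+1)^\kappa W^{-\kappa}$ for $v\le w$. This gives
\begin{equation}\label{f2}
Y^-(x)+\frac{\kappa C\,\Omega_1(w)}W\ge\frac{\Omega_1(w)}{x^\kappa W^\kappa}\,\Xi(w),
\end{equation}
where
$$
\Xi(w)=\kappa Cx^\kappa W^{\kappa-1}-x^{\kappa-1}W^\kappa-(1-\kappa)\int_1^w(v+b)^{\kappa-2}(v+1)^\kappa\,dv.
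$$
Our hypothesis says that $\Xi(1)=(2\beta)^{\kappa-1}(\kappa C\beta-2)\ge0$. Differentiation gives
$$
\Xi'(w)=\kappa C(1-\kappa)(1-b)\,\frac{(xW)^{\kappa-1}}W.
$$
Since $(xW)^{\kappa-1}$ decreases with $w$,
$$
\Xi(w)\ge\kappa C(1-\kappa)(1-b)(xW)^{\kappa-1}\log(W/2).
$$
Adding \eqref{f1} and \eqref{f2}, and using $x\le W$, we obtain $J^-\ge0$.

\medskip
\noindent\textbf{Second step.} \textit{$J^+\ge0$ for $0<w\le2$.}

Here $Y^+(x)=b^{\kappa-1}x^{-\kappa}$, and only singletons contribute to $\Phi_1$. If $\psi(t)=W$, then $t\ge W$, and \eqref{del} gives
$$
\Phi_1(W)=\frac\kappa{t\psi'(t)}\le\frac\kappa{W-a}.
$$
The assertion is now Lemma \ref{lb}(2).

\medskip
\noindent\textbf{Third step.} \textit{$J^+\ge J^-$ for $w>2$.}

Write $\Phi=\Phi_0+\Phi_1$. The number $\tilde u(e)$ is a sum of one term for each element $t$ of $e$. This term is $\psi(t)$ if $t=\min e$, and $t$ otherwise. To compute $W\Phi(W)$, we select one term and integrate over its element $t$, keeping $e'=e\setminus\{t\}$ fixed.

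As $t$ runs through $(1,\infty)$, $\tilde u(e'\cup\{t\})$ increases continuously from $u(e')+1$ to $\infty$. So each $e'$ with $u(e')<w$ contributes exactly once. Its contribution is $\kappa\psi(t)/(t\psi'(t))$ if $t$ is the least element, and $\kappa$ otherwise. By \eqref{del},
$$
\psi(t)/t-\psi'(t)\le a(1-\log t)_+/t.
$$
For $e'=\emptyset$ we have $t\ge W>3$, so the contribution is at most $\kappa$. Consequently
$$
W\Phi(W)\le\kappa\Omega(w)+\kappa\int_1^\infty\frac{a(1-\log t)_+}t\cdot\frac1t\,\omega\Big(\frac{W-\psi(t)}t\Big)\,dt.
$$
Put $v=W-\psi(t)\ge W-t$. The integrand vanishes unless $v\ge t$. In that case $v\ge W/2$, and \eqref{om} gives $t^{-1}\omega(v/t)\le2\kappa\Omega(w)/W$. Since $\int_1^\infty(1-\log t)_+\,dt/t=1/2$, we get
$$
\Phi(W)\le\frac{\kappa\Omega(w)}W\Big(1+\frac{\kappa a}W\Big).
$$
Now use Lemma \ref{lb}(3), together with $x=W-(1-b)$ and $W/w\le3/2$:
$$
\frac{xW(J^+-J^-)}{\kappa C\,\Omega(w)}\ge1-b-\frac{3(\kappa-b)}{4\kappa}-\kappa a=\frac14-\kappa a-\frac{b(4\kappa-3)}{4\kappa}.
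$$
If $\kappa\le3/4$, this is nonnegative because $\kappa a\le1/4$. If $\kappa>3/4$, it is nonnegative because $\kappa a\le1-\kappa$ and $b<\kappa$.
\end{proof}

\section{Dimensions $\kappa\le\kappa_0$}\label{low}

\begin{proof}[Proof of Theorem \ref{main}(1)]
In view of \eqref{ri}, it is enough to construct, for each $s>0$ and each sign $\epsilon$, a family of sequences attaining $F^\epsilon(s)$. Take $X=1$, $z=D^{1/s}$ and
$$
\log z_0=(\log D)^{2/3},\qquad L=\log D+(\log D)^{5/6},\qquad y_0=\frac{\log z_0}L.
$$
Choose $z_0<z_1<\dots<z_N=z$ with $c\le\log(z_{i+1}/z_i)\le2c$. If the constant $c$ is large enough, \eqref{dim} gives
$$
G_i:=\sum_{z_i\le p<z_{i+1}}g(p)\gg\frac1{\log D}.
$$
Define $y_0<y_1<\dots<y_N$ by $\nu([y_i,y_{i+1}))=G_i$. By \eqref{mert},
\begin{equation}\label{yi}
y_i=\frac{\log z_i}L\big(1+O(1/\log z_0)\big).
\end{equation}

Give the subsets $m$ of $[y_0,\infty)$ the measure $y_0^\kappa\J$, which is nonnegative by Theorem \ref{tpos}. Label each point of $m\cap[y_i,y_{i+1})$, $i<N$, independently with a prime $p\in[z_i,z_{i+1})$, chosen with probability $g(p)/G_i$. Let $n_1$ be the product of the distinct labels. Let $n_0$ be an independent product of primes $p<z_0$, each included independently with probability $g(p)$. We take $a_n$ to be the mass of the event $n_0n_1=n$.

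By Theorem \ref{tcor}, \eqref{mert} and \eqref{yi},
$$
S(\A,z)=V(z_0)\,(y_0/y_N)^\kappa F^\epsilon(1/y_N)=V(z)\big(F^\epsilon(s)+o(1)\big),
$$
because $1/y_N$ tends to $s$ from above.

It remains to bound the remainders. Let $d<D$ divide $P(z)/P(z_0)$. Let $M_d$ be the number of subsets of $m$ whose labels are the primes of $d$, each occurring once. By \eqref{yi}, such a subset has $\ell/y_0\gg(\log D)^{1/6}$. Theorem \ref{tcor} then shows that the integral of $M_d$ is
$$
g(d)\big(1+O(\exp(-c_1(\log D)^{1/6}))\big)
$$
for some $c_1>0$.

We have $M_d=\one_{d\mid n_1}$ unless two points receive the same label. For each $m$, this has probability $O(|m|^2\log D/z_0)$. In every case $\sum_d|M_d-\one_{d\mid n_1}|\le2^{|m|}$, and $|m|\le2/y_0\ll(\log D)^{1/3}$. Finally, the primes below $z_0$ are exactly independent of the others, and $\sum_{d\mid P(z)}g(d)\ll(\log D)^\kappa$. Altogether, $R(D,z)$ is smaller than every negative power of $\log D$. In particular it is $o(V(z))$.
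\end{proof}

\section{Dimensions $\kappa_0<\kappa<1$}\label{high}

We now have $\kappa\beta<4\kappa-2$. Fix $s\ge\beta$, a sign $\epsilon$, and a family of sequences with $R(D,z)=o(XV(z))$. For $d\mid P(z)$, let $k(d)$ be the number of its prime factors and $p(d)$ the least of them, with $p(1)=z$. Define the type $\epsilon(d)=\epsilon(-1)^{k(d)}$, and put
$$
x(d)=\frac{\log(D/d)}{\log p(d)},\qquad
\E(d)=\epsilon(d)\Big(g(d)XV(p(d))F^{\epsilon(d)}(x(d))-S(\A_d,p(d))\Big).
$$
We have to show that $\E(1)\ge(c+o(1))XV(z)$, with $c>0$ independent of the family.

The \emph{segments} of $d$ are the products of its $j$ largest primes, $1\le j\le k(d)$. Following Rosser's construction, call $d$ \emph{admissible} if $x>\beta$ for each of its segments of type $-$. Call $d$ \emph{discarded} if $d/p(d)$ is admissible and $d$ is not. An admissible $d$ of type $+$ has $x(d)>b$. A discarded $d$ has $\E(d)=S(\A_d,p(d))$.

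\begin{lemma}\label{ldef}
For fixed $\tau>0$ with $\tau<1/s$, the sum of $|\E(d)|$ over the admissible and discarded $d$ with $p(d)\ge D^\tau$ is at most $K_\tau\E(1)+o(XV(z))$, where $K_\tau$ depends only on $\tau$.
\end{lemma}

\begin{proof}
Call an error negligible if it is
$$
o(g(d)XV(z))+O\Big(\sum_{e\mid P(p(d)),\ de<D}|r_{de}|\Big).
$$
Since $k(d)$ is bounded, such errors add up to $o(XV(z))$. For admissible $d$, let $\E_0(d)$ be defined like $\E(d)$, with $D^\tau$ in place of $p(d)$. Buchstab's identity, \eqref{buch} and \eqref{mert} give
$$
\E(d)=\E_0(d)+\sum_{D^\tau\le p<p(d)}\E(dp)
$$
up to a negligible error. Each $dp$ here is admissible or discarded. By \eqref{ri}, all the terms are nonnegative up to negligible errors. Induction on $k$ shows that the $d$ with $k(d)=k$ contribute at most $\E(1)+o(XV(z))$.
\end{proof}

For a pair of functions $h=(h^+,h^-)$ vanishing for large $x$, define
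$$
(\N h)^\pm(x)=\int_1^\infty h^\mp(x+t)\,d\nu(t).
$$
At each point, the series for $e^{\pm\N}h$ is a finite sum.

\begin{lemma}\label{lh}
There are $X_0$ and functions $h^+$, $h^-$ of bounded variation, vanishing outside $(b,X_0]$ and $(\beta,X_0]$ respectively, such that $H=e^\N h$ satisfies
$$
H^+\le0\ \text{ on }(b,\infty),\qquad H^-\le0\ \text{ on }(\beta,\infty),\qquad H^-(\beta-2)<0,
$$
and such that $\mathcal I=\int(h^+F+h^-f)\,dx>0$.
\end{lemma}

\begin{proof}
By Lemmas \ref{lom} and \ref{lY} and by \eqref{om},
$$
\lim_{x\downarrow\beta}\frac{-Y^-(x)}{\omega_0(W)}=\frac2{\kappa\beta},\qquad
\lim_{x\to\infty}\frac{Y^+(x)}{\omega_1(W)}=\frac1{2\kappa-1}.
$$
The first limit is the larger one. Choose $C_1$ between them. There are compact intervals $I_-,I_+\subset(\beta,\infty)$ such that $Y^-<-C_1\omega_0(W)$ on $I_-$ and $Y^+<C_1\omega_1(W)$ on $I_+$.

Take positive multiples $G^\pm$ of $\one_{I_\pm}$ with $\int G^-\omega_0(W)\,dx=\int G^+\omega_1(W)\,dx$. Then $\int(G^+Y^++G^-Y^-)\,dx<0$. After increasing $G^+$ slightly, we have both
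\begin{equation}\label{G}
\int(G^+Y^++G^-Y^-)\,dx<0,\qquad\int\big(G^-\omega_0(W)-G^+\omega_1(W)\big)\,dx<0.
\end{equation}

Let $h$ equal $-e^{-\N}G$ on the region $\{(+,x):x>b\}\cup\{(-,x):x>\beta\}$, and $0$ elsewhere. The maps $(\pm,x)\mapsto(\mp,x+t)$, $t>1$, send this region into itself, so $H=-G$ on it. They also send $(-,\beta-2)$ into the region. Hence $H^-(\beta-2)=(e^{-\N}G)^-(\beta-2)$, which is the second integral in \eqref{G}. By the definition of $Y^\pm$, the number $\mathcal I$ is $-A_0$ times the first integral in \eqref{G}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Put $J=\lceil X_0\rceil+6$ and $Z=J+2$. We shall choose a small $\gamma$, then a small $\eta$, then a large $\Lambda$, and finally let $D\to\infty$. Implied constants are independent of $\gamma$, $\eta$ and $\Lambda$. The letter $K$ denotes constants which may depend on them, but not on $D$ or $\A$. The function $H^-$ is continuous near $\beta-2$, so we may assume that it is bounded above by a negative constant on $[\beta-2-\gamma,\beta-2+\gamma]$.

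We consider only squarefree $d$ whose primes lie in $[q,q^Z]$, where $q=p(d)$. The \emph{size} of a prime $p\mid d$ is $\log p/\log q$. The discrepancy of $d$ is
$$
\dis(d)=\sup_I\Big|\Lambda^{-1}\#\{p\mid d:\ p>q,\text{ the size of $p$ lies in }I\}-\nu(I)\Big|,
$$
where $I$ runs over the subintervals of $[1,Z]$. If $\dis(d)\le3\eta$ and $x(d)$ is bounded, then $k(d)$ and $\log D/\log q$ are both of order $\Lambda$. So $q^Z<z$ for large $\Lambda$, and $q\ge D^\tau$ for some $\tau=\tau(\Lambda)>0$. Lemma \ref{ldef} therefore applies to the divisors below. Define
$$
\varpi(d)=\frac{V(z)}{V(q)}\,\frac{\log D}{\log q}\,Z^{-\kappa\Lambda}\Lambda^{k(d)-1},\qquad
\lambda(d)=\varpi(d)\,h^{\epsilon(d)}(x(d))\,\one_{\dis(d)\le\eta}.
$$
We estimate $\Sigma=\sum_d\lambda(d)S(\A_d,p(d))$ from below and from above.

\medskip
\noindent\textbf{First step.} \textit{Suppose that $\dis(d)\le2\eta$ and $x=x(d)\ge-JZ$.}

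\noindent
\textit{(a) If $d$ has type $+$ and $x>b+\gamma$, it is admissible. If $d$ has type $-$ and $x>\beta-2+\gamma$, it is admissible for $x>\beta$ and discarded for $x\le\beta$.}

\noindent
\textit{(b) If $d$ has type $+$ and $x<b-\gamma$, or type $-$ and $x<\beta-2-\gamma$, it has a discarded divisor $d'$ with $p(d')=q$. If $x\le-5$, we can arrange that $|x(d')-b+\frac12|<\frac1{10}$.}

For small $\eta$ and large $\Lambda$, the integer $d$ has as many primes as we please with sizes in each subinterval of $[1,Z]$ of length $\gamma/(100JZ)$.

For (a), we only use that $d$ has at least $2Z+2$ primes with sizes in $(1,1+\gamma/2]$. Consider a segment of type $-$ which omits $j\ge1$ primes. We must show that its value of $x$ exceeds $\beta$. It is enough that $x+j>\beta t$, where $t$ is the size of its least prime. If $j\le2Z+2$, then $t\le1+\gamma/2$, and the parity of $j$ gives $x+j>\beta+\gamma\ge\beta t$. If $j>2Z+2$, then $x+j>2Z\ge\beta t$.

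For (b), we delete primes other than $q$ and apply (a). If $x>-5$, delete one prime (type $+$) or two primes of nearly equal size (type $-$), with total size close to $\beta-\gamma/2-x$. If $x\le-5$, put $T=b-\frac12-x$. Choose $j\in\{\lfloor T/2\rfloor-1,\lfloor T/2\rfloor\}$ with the parity that leads to type $-$, and delete $j$ primes of size close to $T/j\in[2,6]$.

\medskip
\noindent\textbf{Second step.} \textit{If $\Lambda$ is large enough in terms of $\eta$, then}
\begin{equation}\label{lower}
\Sigma\ge\Big(\frac\kappa2\,\mathcal I-O(\gamma+\eta)\Big)XV(z)-K\E(1)+o(XV(z)).
\end{equation}

Let $\Pi$ be a Poisson process on $(1,Z]$ with intensity $\Lambda\nu$. It models the sizes of the primes of $d/q$. Note that $\log D/\log q$ is $x(d)+1$ plus the sum of these sizes. Hence \eqref{mert} gives
\begin{equation}\label{pois}
\sum_d\varpi(d)g(d)V(q)\,\varphi(d)=V(z)\Big(\kappa\,\mathbb E\int\varphi(\Pi,x)\,dx+o(1)\Big)
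\end{equation}
for each Riemann integrable function $\varphi$ of the sizes and of $x$, supported where $x$ is bounded and the discrepancy is at most $3\eta$. We choose $\eta$ so that the discrepancy of $\Pi$ has no atom at the thresholds we use.

As $\Lambda\to\infty$, the parity of $|\Pi|$ becomes equidistributed. Also, the probability that the discrepancy of $\Pi$ exceeds $\eta/4$ tends to zero exponentially. This follows from the Chernoff bound, applied to the cells of a fixed fine partition of $(1,Z]$.

For a bounded interval $I\subset[b/2,\infty)$, the upper bound in \eqref{ri} and \eqref{pois} give
\begin{equation}\label{ub}
\sum_{x(d)\in I,\ \dis(d)\le3\eta}\varpi(d)S(\A_d,p(d))\ll|I|\,XV(z)+o(XV(z)).
\end{equation}
If we add the condition $\dis(d)>\eta/4$, the main term gains a factor which is exponentially small in $\Lambda$.

By (a), each $d$ with $\lambda(d)\ne0$ is admissible, except possibly those of type $+$ with $b<x\le b+\gamma$. We bound these exceptions by \eqref{ub}. For the others, Lemma \ref{ldef} lets us replace $S(\A_d,p(d))$ by its main term, and \eqref{pois} evaluates the sum. This proves \eqref{lower}.

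\medskip
For the upper bound, write $\Sigma=\sum_na_n\Theta(n)$. Here $\Theta(n)$ is the sum of $\lambda(d)$ over the $d\mid n$ whose least prime is the least prime $q$ of $n$. Let $n^*$ be the product of the distinct primes of $n$ in $[q,q^Z]$. Let $\mathcal B(n)$ be the number of discarded $d\mid n^*$ with $p(d)=q\ge D^\tau$. By Lemma \ref{ldef},
\begin{equation}\label{Bn}
\sum_na_n\mathcal B(n)\le K\E(1)+o(XV(z)).
\end{equation}

\medskip
\noindent\textbf{Third step.} \textit{If $\mathcal B(n)\ge1$, then $|\Theta(n)|\le K\mathcal B(n)$.}

This is clear if $k(n^*)\le K$, so we may assume that $k(n^*)$ is as large as we wish in terms of $\Lambda$. Let $k_0$ be an upper bound for $k(d)+J$ on the support of $\lambda$. Cut $(1,Z]$ into cells of length at most $1/(100k_0)$, with $1+\gamma/2$ as one of the endpoints. Let $t_i$ be the left endpoint of the $i$th cell, and $N_i$ the number of primes of $n^*$ with sizes in it. We ignore empty cells. Let $i_0$ maximize $(\log N_i)/t_i$, and call the maximum $\theta$. Then $N_{i_0}\ge(\max N_i)^{1/Z}\ge k_0$.

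Take a divisor $d$ occurring in $\Theta(n)$, with $k_i$ primes in the $i$th cell. Multiply it by $J$ further primes of $n^*$ from the cell $i_0$, so that $x\le-5$. By (b), we then obtain a discarded $d'$ with $|x(d')-b+\frac12|<\frac1{10}$. Let $k_i'$ be its cell counts. By the proof of (a), every divisor of $n^*$ with least prime $q$ and these cell counts is discarded.

Since $x(d)>b$, we have $\sum(k_i'-k_i)t_i\ge0$. Also $k_i'\le k_i$ for $i\ne i_0$. Hence
$$
\sum(k_i'-k_i)\log N_i\ge\theta\sum(k_i'-k_i)t_i\ge0,
$$
and so
$$
\prod\binom{N_i}{k_i}\le\prod N_i^{k_i}\le\prod N_i^{k_i'}\le K\prod\binom{N_i}{k_i'}\le K\mathcal B(n).
$$
There are at most $K$ vectors $(k_i)$, and $|\lambda|\le K$. This proves the step.

\medskip
\noindent\textbf{Fourth step.} \textit{The $n$ with $\mathcal B(n)=0$ contribute at most $(O(\gamma+\eta)+o(1))XV(z)$ to $\Sigma$.}

Let $\mathcal B(n)=0$, and suppose that $\Theta(n)$ has a nonzero term $\lambda(d)$. If $x(n^*)\le-5$, we could multiply $d$ by at most $J$ primes of $n^*$ to reach $x\le-5$, and (b) would give a discarded divisor. So $x=x(n^*)>-5$. It follows that $k(n^*/d)\le J$ and $\dis(n^*)\le2\eta$. By (a) and (b), one of the following holds:
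\begin{itemize}
\item[(i)] $n^*$ has type $+$ and $b<x\le X_0$, or type $-$ and $\beta<x\le X_0$;
\item[(ii)] $n^*$ has type $+$ and $b-\gamma\le x\le b$;
\item[(iii)] $n^*$ has type $-$ and $|x-(\beta-2)|\le\gamma$.
\end{itemize}
Deleting $j$ primes from $n^*/q$ divides $\varpi$ by $\Lambda^j$, changes the type $j$ times, and increases $x$ by the sum of their sizes. In particular $|\Theta(n)|\ll\varpi(n^*)$.

Suppose that $\dis(n^*)>\eta/2$. Deleting three primes gives a divisor $d''$ with $1\le x(d'')\le X_0+3Z$, $\ \eta/4<\dis(d'')\le3\eta$ and $\varpi(n^*)=\Lambda^3\varpi(d'')$. By the remark after \eqref{ub}, these $n$ contribute $(O(\eta)+o(1))XV(z)$ if $\Lambda$ is large.

Suppose that $\dis(n^*)\le\eta/2$. Deleting at most $J$ primes then leaves the discrepancy at most $\eta$. Since $h^\pm$ have bounded variation, we may replace the sum over each deleted prime by an integral against $\Lambda\nu$. The restriction to sizes at most $Z$ has no effect, because $Z\ge X_0+2$. We obtain
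$$
\Theta(n)=\varpi(n^*)\big(H^{\epsilon(n^*)}(x)+O(\eta)\big).
$$
In case (iii) this is negative for small $\eta$. In case (i) it is at most $O(\eta)\varpi(n^*)$, by Lemma \ref{lh}. In case (ii) it is $O(\varpi(n^*))$. Applying \eqref{ub} with $d=n^*$ to cases (i) and (ii) proves the step.

\medskip
The last three steps and \eqref{Bn} give
$$
\Big(\frac\kappa2\,\mathcal I-O(\gamma+\eta)\Big)XV(z)\le K\E(1)+o(XV(z)).
$$
For small $\gamma$ and $\eta$, this is the required lower bound for $\E(1)$. The two choices of $\epsilon$ give $F^*(s)<F(s)$ and $f^*(s)>f(s)$.

In particular $f^*(\beta)>0$. Let $s$ be slightly smaller than $\beta$, and put $z_1=D^{1/\beta}$. Buchstab's identity and \eqref{ri} give
$$
S(\A,z)=S(\A,z_1)-\sum_{z_1\le p<z}S(\A_p,p)\ge\big(f^*(\beta)-O(\beta-s)+o(1)\big)XV(z).
$$
Hence $f^*(s)>0$ for some $s<\beta$, that is, $\beta^*<\beta$.
\end{proof}

\begin{remark}
For $\kappa=1$ we have $\beta=2$, and the two limits in the proof of Lemma \ref{lh} coincide. So the argument gives no improvement at $\kappa=1$, in agreement with Selberg's examples.
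\end{remark}

\section{Proofs of the lemmas in Section \ref{pre}}\label{proofs}

\begin{proof}[Proof of Lemma \ref{lom}]
By \eqref{om}, the function $\Psi=\Omega_0-\Omega_1$ satisfies $v\Psi'(v)=-\kappa\Psi(v-1)$. Hence
$$
v\Psi(v)=\int_0^v\Psi-\kappa\int_0^{v-1}\Psi,
$$
so $\Psi$ cannot have a first zero in $(0,\infty)$. Thus $0<\Psi\le1$ there.

The Laplace transform of $d\Omega$ is $\exp\int_1^\infty e^{-\xi t}\,d\nu(t)$, which is asymptotic to a positive multiple of $\xi^{-\kappa}$ as $\xi\to0$. Karamata's Tauberian theorem (\cite[XIII.5]{Fe}) shows that $\Omega(v)$ is asymptotic to a positive multiple of $v^\kappa$. The same then holds for $\Omega_0=(\Omega+\Psi)/2$.

By \eqref{om}, the second assertion amounts to $\Omega_1(v)\le(1+1/v)\Omega_0(v-1)$ for $v\ge1$. For $v\le4$, equation \eqref{om} gives $\Omega_1(v)\le\kappa\,\Omega_0(v-1)\log v$, and $\frac67\log4<\frac54$. For $v\ge4$, it gives, together with $\Omega_1\le\Omega_0$,
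$$
\Omega_1(v)\le\Omega_0(v-1)\Big(1+\kappa\log\frac v{v-1}\Big).
$$
Finally, $\kappa v\log\frac v{v-1}\le\frac{24}7\log\frac43<1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lY}]
Put $P_\pm=(F_b\pm f)/A_0$ and $E_\pm=d\Omega_0\mp d\Omega_1$, so that $Y^+\pm Y^-=P_\pm*E_\pm$. As distributions on the real line, \eqref{dde} and \eqref{om} read
\begin{equation}\label{dist}
(xP_\pm)'=(1-\kappa)P_\pm\pm\kappa P_\pm(x-1)+\mu_\pm,\qquad(xE_\pm)'=\mp\kappa E_\pm(x-1).
\end{equation}
Here $\mu_\pm=\delta(x-b)$ if $\kappa>1/2$, and $\mu_\pm=\pm B\delta(x-1)$ otherwise.

Multiplication by $x$ is a derivation for convolution, so the delayed terms cancel. Thus $Y=P_\pm*E_\pm$ satisfies $xY'+\kappa Y=\mu_\pm*E_\pm$. If $\kappa>1/2$, then $Y=0$ for $x<b$. If $\kappa\le1/2$, then $Y=Ax^{-\kappa}$ on $(0,1)$. Multiplying the equation by $x^{\kappa-1}$ and integrating gives the formulas.
\end{proof}

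\begin{proof}[Proof of Lemma \ref{lb}]
Put $Q=P_-\ge0$ and $\bar Q(x)=\int_x^\infty Q$. Integrating \eqref{dist} gives
\begin{equation}\label{Qbar}
xQ(x)=\kappa\bar Q(x-1)-(1-\kappa)\bar Q(x),\qquad x>b.
\end{equation}
Letting $x\downarrow b$, we find $\bar Q(b)=C$. Integrating \eqref{Qbar} over $x>b$, we find
\begin{equation}\label{mom}
\int(x-b)Q(x)\,dx=C\mu,\qquad\mu:=\frac{\kappa-b}{2(1-\kappa)}.
\end{equation}
In particular $b<\kappa$.

\medskip
\noindent\textit{Parts (1) and (2).} The function $x^\kappa Q(x)$ is nonincreasing on $(b,\infty)$, so $Q(x)\le b^{\kappa-1}x^{-\kappa}$. This majorant has mass $C$ on $[b,Eb]$, where
$$
E=(1+\rho)^{1/(1-\kappa)}=(1+\rho)^{2+1/\rho}\ge2.7\,(1+\tfrac32\rho).
$$
The last inequality follows from $\log(1+\rho)\ge2\rho/(2+\rho)$. The first moment of $Q$ is at least that of the majorant on $[b,Eb]$. By \eqref{mom}, this says
$$
\frac{1+\rho-b}{2(1-\kappa)}\ge\frac{b\,((1+\rho)E-1)}{2-\kappa}.
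$$
Since $\kappa=(1+\rho)/(1+2\rho)$, it simplifies to
\begin{equation}\label{bup}
b\le\frac{1+3\rho}{1+2\rho E}.
\end{equation}
Therefore
$$
\kappa a\le\frac{(1+\rho)(1+3\rho)}{5.4\,(1+2\rho)(1+\frac32\rho)}<\frac14.
$$
The lower bound for $E$ also gives $(3+5\rho)E\ge2(1+2\rho)(4+3\rho)$. With \eqref{bup}, this yields
\begin{equation}\label{key}
1-b-a\ge\tfrac12(1-\kappa)Eb.
\end{equation}
Since $(1-\kappa)E\ge\rho$, we get $1-b\ge\frac32a$. In particular $\kappa Cb=b+a\le1$, which is equivalent to $\kappa a\le1-\kappa$. This proves (1).

The maximum of $\kappa Cb^{1-\kappa}x^\kappa-x$ over $x>0$ is $(1-\kappa)\kappa^{\kappa/(1-\kappa)}Eb$. As $\kappa^{\kappa/(1-\kappa)}\le1/2$, part (2) follows from \eqref{key}.

\medskip
\noindent\textit{Part (3).} We have $Y^+-Y^-=Q*d\Omega$. By \eqref{om},
$$
\int_{[0,w]}vQ(x-v)\,d\Omega(v)=\kappa\int_{[0,w]}\big(C-\bar Q(x-v-1)\big)\,d\Omega(v).
$$
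Write $x=v+(x-v)$, and apply \eqref{Qbar} to $(x-v)Q(x-v)$. We obtain
$$
x(Y^+-Y^-)=\kappa C\,\Omega(w)-(1-\kappa)\int_{[0,w]}\bar Q(x-v)\,d\Omega(v).
$$
Since $\Omega(v)/v$ decreases, the interval $[w-T,w]$ has $d\Omega$-mass at most $T\Omega(w)/w$ for every $T>0$. So the last integral is at most
$$
\frac{\Omega(w)}w\int_0^\infty TQ(b+T)\,dT=\frac{C\mu\,\Omega(w)}w.
$$
This proves (3).

\medskip
\noindent\textit{Part (4).} The expression in question has the sign of
$$
\chi(\kappa)=b-3+\frac2\kappa=b-\frac{1-\rho}{1+\rho}.
$$
Clearly $\chi>0$ for $\kappa\le2/3$. For $\kappa\ge6/7$ we have $\rho\le1/5$, and then
$$
2(1-\rho)E\ge5.4+2.7\rho-8.1\rho^2>5+3\rho.
$$
By \eqref{bup}, this implies $\chi<0$. It remains to show that $\chi$ is smooth and that $\chi'<0$ at each of its zeros.

We use the adjoint function of \cite{I}, which up to a positive factor is
$$
U_\kappa(x)=\int_0^\infty\Big(1-\exp\Big(-x\xi+\kappa\int_0^\xi\frac{1-e^{-t}}t\,dt\Big)\Big)\xi^{-2\kappa}\,d\xi.
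$$
It is smooth in $(x,\kappa)$, strictly increasing and concave in $x>0$, and it satisfies
\begin{equation}\label{adj}
(xU_\kappa(x))'=\kappa U_\kappa(x)+\kappa U_\kappa(x+1).
\end{equation}
Integrate the equation \eqref{dist} for $Q$ against $U_{\kappa'}$. This gives
$$
U_{\kappa'}(b)=-(\kappa'-\kappa)\int Q(x)\big(U_{\kappa'}(x)+U_{\kappa'}(x+1)\big)\,dx.
$$
So $U=U_\kappa$ vanishes at $b$, the function $b(\kappa)$ is smooth, and
$$
\frac{db}{d\kappa}\,U'(b)=\int Q(x)\big(U(x)+U(x+1)\big)\,dx\le C\big(\mu U'(b)+U(\beta)+\mu U'(\beta)\big),
$$
by concavity and \eqref{mom}.

Equation \eqref{adj} at $x=b$ gives $\kappa U(\beta)=bU'(b)$. At $x=\beta$, with concavity, it gives $(\beta-\kappa)U'(\beta)\le(2\kappa-1)U(\beta)$. Thus
$$
\frac{db}{d\kappa}\le C\Big(\mu+\frac b\kappa\Big(1+\frac{(2\kappa-1)\mu}{\beta-\kappa}\Big)\Big).
$$
At a zero of $\chi$ we have $b=(3\kappa-2)/\kappa$ and $\mu=(2-\kappa)/(2\kappa)$. The right side is then smaller than $2/\kappa^2$ exactly when
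$$
(2\kappa-1)(3\kappa-2)(2-\kappa)<\kappa^2(4\kappa-2-\kappa^2).
$$
The right side of this inequality exceeds the left by $(1-\kappa)^2(8\kappa-4-\kappa^2)$, which is positive on $(2/3,1)$. Hence $\chi'<0$ at every zero, and $\chi$ has exactly one zero.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B} Z. Brady, \emph{Sieves and iteration rules}, Ph.D. thesis, Stanford University, 2017.

\bibitem{DH} H. G. Diamond and H. Halberstam, \emph{A higher-dimensional sieve method}, Cambridge Tracts in Mathematics 177, Cambridge University Press, 2008.

\bibitem{Fe} W. Feller, \emph{An introduction to probability theory and its applications}, Vol. II, 2nd ed., Wiley, 1971.

\bibitem{FM} K. Ford and J. Maynard, \emph{On the theory of prime producing sieves}, arXiv:2407.14368.

\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Colloquium Publications 57, American Mathematical Society, 2010.

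\bibitem{HB} D. R. Heath-Brown, \emph{Lectures on sieves}, arXiv:math/0209360.

\bibitem{I2} H. Iwaniec, \emph{The half dimensional sieve}, Acta Arith. \textbf{29} (1976), 69--95.

\bibitem{I} H. Iwaniec, \emph{Rosser's sieve}, Acta Arith. \textbf{36} (1980), 171--202.

\bibitem{ILR} H. Iwaniec, J. van de Lune and H. J. J. te Riele, \emph{The limits of Buchstab's iteration sieve}, Report ZW 129/79, Mathematisch Centrum, Amsterdam, 1979.

\bibitem{S} A. Selberg, \emph{Lectures on sieves}, in Collected Papers, Vol. II, Springer, 1991.

\end{thebibliography}

\end{document}
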